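\documentclass{amsart}

\title{Classification of trigonometric $K$-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\usepackage{cleveref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\crefname{section}{Section}{Sections}
\crefname{lemma}{Lemma}{Lemmas}
\crefname{theorem}{Theorem}{Theorems}
\crefname{corollary}{Corollary}{Corollaries}
\crefname{proposition}{Proposition}{Propositions}
\crefname{definition}{Definition}{Definitions}
\crefname{remark}{Remark}{Remarks}

\newcommand{\bfk}{\Bbbk}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
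\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\fn}{\mathfrak n}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ex}{\mathsf e}
\newcommand{\Ins}{I_{\mathrm{ns}}}
\newcommand{\Bcs}{B_{\mathbf c,\mathbf s}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\begin{abstract}
We classify the invertible solutions of the reflection equation with spectral parameter for all simple finite-dimensional modules over all quantum affine algebras, twisted or untwisted, at generic $q$.
There are two kinds of solutions.
Those of the first kind are the intertwiners of quantum symmetric pair subalgebras, and are described by generalized Satake diagrams with explicit parameters.
Those of the second kind are triangular.
They arise from the intertwiners of restricted rank one by conjugation with $q$-exponentials of root vectors, and are described by an explicit finite set of sequences of orthogonal roots.
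In particular, every invertible solution is proportional to a rational matrix, and every symmetrizable one comes from a generalized Satake diagram.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The reflection equation is the boundary counterpart of the Yang--Baxter equation.
It was introduced by Cherednik \cite{Che84} and Sklyanin \cite{Skl88}, and its solutions, called $K$-matrices, describe integrable boundary conditions for spin chains and lattice models.
Its algebraic side is the theory of quasitriangular comodule algebras, braided module categories and reflective algebras \cite{BK19,Kol20,LWY25}.

A basic problem is to find all $K$-matrices belonging to a given $R$-matrix.
For a finite-dimensional factorizable Hopf algebra, Sugitani \cite{Sug26} solved this problem by means of Hopf modules.
The $R$-matrices used in integrable models, however, depend on a spectral parameter.
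The trigonometric ones come from finite-dimensional modules over a quantum affine algebra.
For two such modules $V$ and $W$, Cherednik's general form of the reflection equation \cite{Che92} reads
\begin{equation}\label{eq:RE}
\begin{split}
&R_{WW}(w/z)_{21}\,K(w)_2\,R_{WV}(zw)\,K(z)_1\\
&\qquad=K(z)_1\,R_{WV}(zw)_{21}\,K(w)_2\,R_{VV}(w/z),
\end{split}
\end{equation}
where $K(z)$ maps $V$ to $W$.
The standard reflection equation is the case $W=V$, and the transposed one is the case where $W$ is a dual of $V$.

This equation has been approached in two ways.
The first is to solve it entry by entry.
This was done for the six-vertex model in \cite{dVGR94}, and long lists of solutions for the vector representations of classical type are given in \cite{MLS06}.
Regelskis and Vlaar \cite{RV18} found all invertible solutions for the vector representation of type $A_n^{(1)}$.
Their list contains a symmetric class and a triangular class.
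The second way is to construct solutions as intertwiners of coideal subalgebras \cite{DM03}, especially of the quantum symmetric pair subalgebras of Letzter and Kolb \cite{Let02,Kol14}.
Regelskis and Vlaar \cite{RV16} extended these subalgebras to generalized Satake diagrams and computed the intertwiners for the vector representations of untwisted classical type.
They conjectured that this accounts for all solutions on these representations which are symmetric up to diagonal conjugation.
Appel and Vlaar \cite{AV22,AV25} later constructed such solutions for all simple modules over untwisted quantum affine algebras.
The question whether there are other solutions, and what they are, has remained open for general modules.

The purpose of this paper is to answer this question.
Let $V$ and $W$ be nontrivial simple modules over a quantum affine algebra of any type, with $q$ transcendental.
We prove in \cref{thm:main} that the invertible solutions of \eqref{eq:RE} are exactly the operators
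\begin{equation}\label{eq:main}
K(z)=\pi_{W,1/z}(x)\,K_0(z)\,\pi_{V,z}(x)^{-1},
\qquad x=\ex_{\beta_1}(a_1)\cdots\ex_{\beta_n}(a_n).
\end{equation}
Here $K_0$ is an intertwiner of the subalgebra attached to a generalized Satake diagram, and $\ex_\beta(a)$ is a $q$-exponential of a root vector.
We have $n=0$ unless the diagram has restricted rank one, in which case $(\beta_1,\dots,\beta_n)$ runs over an explicit finite set of sequences of orthogonal roots.
We also determine exactly which parameters and which pairs $(V,W)$ occur.
The solutions with $n>0$ are triangular and are not intertwiners of any quantum symmetric pair subalgebra.
Hence the quantum symmetric pair construction is not exhaustive, but it does yield all symmetrizable solutions, provided that the exceptional parameters found in \cite{BB10} are included (\cref{cor:triangular}).
In this form the expectation of \cite{RV16} holds for all types and all simple modules.
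Non-invertible solutions are not considered here.

Our proof does not use the entries of the $R$-matrix.
As in \cite{Skl88,DM03,KS09}, a solution $K$ gives a right coideal subalgebra $B(K)$.
A Hopf module argument and the invertibility of $K$ show that $B(K)$ contains an element with leading term $F_i$ for every node $i$.
The structure of $B(K)$ is then governed by its intersection $D(K)$ with the positive Borel subalgebra.
If $D(K)$ is graded by the root lattice, then $B(K)$ is a quantum symmetric pair subalgebra.
If not, we transform $K$ into a solution which commutes with a larger torus.
This last step adapts the reflections of coideal subalgebras of Heckenberger and Schneider \cite{HS13} and the character shifts of Heckenberger and Kolb \cite{HK11}.
The quasi $K$-matrix of \cite{BW18,BK19,AV22} is used only for the existence of $K_0$.

\subsection*{Organization of this paper}

\Cref{sec:preliminaries} contains the facts on quantum loop algebras that we need.
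In \cref{sec:statement}, we introduce the combinatorial data and state the classification.
In \cref{sec:coideal}, we define $B(K)$ and identify it when $D(K)$ is graded.
In \cref{sec:intertwiners}, we show that intertwiners are solutions and decide when they exist.
In \cref{sec:gauge}, we treat the ungraded case and finish the proof.
\Cref{sec:examples} gives examples.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Conventions}

The ground field $\bfk$ is algebraically closed of characteristic zero.
We fix $q\in\bfk$ transcendental over $\mathbb Q$, together with compatible rational powers of $q$.
Let $(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix of affine type, with root lattice $Q$, simple roots $\alpha_i$, null root $\delta$, height function $\hgt$, Weyl group $\cW$ and simple reflections $r_i$.
Write $(\alpha_i,\alpha_j)=d_ia_{ij}$ with positive integers $d_i$, and put $q_i=q^{d_i}$.
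The form is positive definite on $\Lambda=(\mathbb Q\otimes Q)/\mathbb Q\delta$.
The image of $\beta\in Q$ in $\Lambda$ is written $\bar\beta$.
The vectors $\bar\alpha_i$ are nonzero and distinct, and $\beta$ is determined by $\bar\beta$ and $\hgt\beta$.

The quantum loop algebra $U$ has generators $E_i,F_i$ ($i\in I$) and $t_\mu$ ($\mu\in\Lambda$).
We put $t_\beta=t_{\bar\beta}$ and $t_i=t_{\alpha_i}$.
The relations are $t_0=1$ for $0\in\Lambda$, $t_\mu t_\nu=t_{\mu+\nu}$,
\begin{gather*}
t_\mu E_i=q^{(\mu,\alpha_i)}E_it_\mu,\qquad t_\mu F_i=q^{-(\mu,\alpha_i)}F_it_\mu,\\
[E_i,F_j]=\delta_{ij}H_i,\qquad H_i:=\frac{t_i-t_i^{-1}}{q_i-q_i^{-1}},
\end{gather*}
and $p_{ij}(E_i,E_j)=p_{ij}(F_i,F_j)=0$ for $i\ne j$, where
$p_{ij}(x,y)=\sum_n(-1)^n\genfrac[]{0pt}{}{1-a_{ij}}{n}_{q_i}x^{1-a_{ij}-n}yx^n$.
It is a pointed Hopf algebra with group-like elements $t_\mu$ and
\[
\Delta(E_i)=E_i\otimes1+t_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes t_i^{-1}+1\otimes F_i .
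\]
We write $\ad(x)u=x_{(1)}uS(x_{(2)})$ and use the usual subalgebras $U^\pm$, $U^0$, $U^{\ge0}$, $U^{\le0}$.
The words \emph{degree}, \emph{homogeneous} and \emph{graded} refer to the $Q$-grading of $U$.
For a subspace $L\subseteq\Lambda$, let $U^0_L$ be the span of the $t_\mu$ with $\mu\in L$.
The Chevalley involution is given by $\omega(E_i)=-F_i$, $\omega(F_i)=-E_i$ and $\omega(t_\mu)=t_{-\mu}$.
The element $E_i'=t_i^{-1}E_i$ satisfies
\begin{equation}\label{eq:Eprime}
\Delta(E'_i)=E'_i\otimes t_i^{-1}+1\otimes E'_i,\qquad
E_i'F_i-q_i^2F_iE_i'=\frac{1-t_i^{-2}}{q_i-q_i^{-1}} .
\end{equation}

A right coideal is stable under $(\id\otimes f)\Delta$ for every linear form $f$.
We use two instances of this.
If $f$ is the coefficient of $t_\mu$ in $U=U^+\otimes U^0\otimes U^-$, we get an operator $P_\mu$.
It projects $U^{\ge0}$ onto $U^+t_\mu$, and $P_{-\bar\alpha_i}(F_i)=F_i$.
If $f$ is the form on $U^{\ge0}$ which sends each $t_\mu E_i'$ to $1$ and vanishes in all other degrees, we get an operator $\partial_i$ on $U^{\ge0}$.
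Up to Cartan factors it is one of Lusztig's skew derivations, so $\bigcap_i\Ker\partial_i=U^0$ by \cite[Lemma~1.2.15]{Lus93}.
If $\partial_i(a)=0$ and $n>0$, then $\partial_i(aE_i'^{\,n})\in\bfk^\times aE_i'^{\,n-1}$.

We also use the following consequence of positive definiteness.
If distinct elements of $\Lambda$ are congruent modulo $L$, then they define distinct characters of $U_L^0$.

\subsection{Lusztig's operators}

Let $T_i$ denote both the automorphism $T''_{i,1}$ of $U$ and the operator on integrable modules which implements it \cite[Chapters 5 and 37]{Lus93}.
We have $T_i(F_i)=-E_i'$, and $T_\sigma(E_i)\in U^+$ whenever $\sigma\in\cW$ and $\sigma\alpha_i>0$.
By \cite[Propositions 5.3.4 and 37.3.2]{Lus93}, there is a power series $\Theta_i$ in $F_i\otimes E_i$ with constant term $1$ such that
\begin{equation}\label{eq:T-coproduct}
T_i|_{M\otimes N}=(T_i\otimes T_i)\Theta_i,\qquad
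(T_i^{-1}\otimes T_i^{-1})\Delta(T_iu)=\Theta_i\Delta(u)\Theta_i^{-1}.
\end{equation}
The second identity involves only finite sums in each bidegree.
Moreover, $\Ker\partial_i\subseteq T_i(U^{\ge0})$ by \cite[Proposition~38.1.6]{Lus93}.

We call a right coideal subalgebra $D\subseteq U^{\ge0}$ \emph{saturated} if $D\cap U^0=U^0_L$ for a subspace $L\subseteq\Lambda$.
The next lemma is a variant of arguments in \cite{HS13,HK11}.

\begin{lemma}\label{lem:reflection}
Let $D$ be saturated.
\begin{enumerate}
\item[\rm(i)] If $D\not\subseteq U^0$, then $E_l'+\epsilon t_l^{-1}\in D$ for some $l\in I$ and $\epsilon\in\bfk$.
\item[\rm(ii)] If $E_j'\in D$, then $D^{[j]}:=T_j^{-1}(D)\cap U^{\ge0}$ is a saturated right coideal subalgebra, and $D=T_j(D^{[j]})\,\bfk[E_j']$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Applying suitable $\partial_i$ and $P_\mu$, we find $y=(\sum_lx_lE_l+x)t_\mu\in D$ with some $x_l\neq0$.
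Applying $\partial_l$ shows that $\bar\alpha_l+\mu\in L$ whenever $x_l\ne0$.
These $\bar\alpha_l$ are therefore separated by $U_L^0$, and we may assume that only one $l$ occurs.
Now multiply by $t_{-\bar\alpha_l-\mu}$.

(ii) By \eqref{eq:T-coproduct}, $(T_j\otimes T_j)\Delta(T_j^{-1}u)$ is conjugate to $\Delta(u)$ by a power series in $E'_j\otimes T_j(E_j)$.
It thus lies in $D\otimes U$ for $u\in D$.
Hence $T_j^{-1}(D)$ and $D^{[j]}$ are right coideal subalgebras, and $D^{[j]}\cap U^0=U^0_{r_jL}$.
If $u\in D$ and $\partial_j^{n+1}u=0$, then $a=\partial_j^nu$ lies in $D\cap\Ker\partial_j\subseteq T_j(D^{[j]})$.
Subtracting a multiple of $aE_j'^{\,n}$ from $u$ gives an element of $D$ killed by $\partial_j^n$.
The last claim follows by induction on $n$.
\end{proof}

Let $X\subsetneq I$.
Then $X$ is of finite type.
We write $Q_X$, $\cW_X$ and $w_X$ for its root lattice, its Weyl group and the longest element.
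The Hopf subalgebra generated by $E_j,F_j,t_j^{\pm1}$ ($j\in X$) is $U_X$, and $U_X^+=U_X\cap U^+$.
For $l\notin X$, the space $\fn_l=\ad(U_X)E_l$ is a simple finite-dimensional $U_X$-module with lowest weight vector $E_l$ and highest weight vector $T_{w_X}(E_l)$ \cite[Lemma~3.5]{Kol14}.
For $\beta=\sigma\alpha_l$ with $\sigma\in\cW_X$, put $Z_\beta=T_\sigma(E_l)$.
This does not depend on $\sigma$, because the stabilizer of $\alpha_l$ in $\cW_X$ is generated by the $r_j$ with $a_{jl}=0$.
Taking $\sigma$ of minimal length, we see that
\begin{equation}\label{eq:TZ}
T_j(Z_\beta)=Z_{r_j\beta}\qquad\text{if } j\in X \text{ and }(\beta,\alpha_j)\le0 .
\end{equation}

\begin{lemma}\label{lem:primitive}
Let $u\in U^+$ be homogeneous of degree $\gamma\notin Q_X$.
Then $\Delta(u)-u\otimes1\in U_XU^0\otimes U$ if and only if $u\in\fn_l$ for some $l\notin X$.
Moreover, $Z_\beta$ is an extremal weight vector of $\fn_l$ for every $\beta\in\cW_X\alpha_l$.
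\end{lemma}

\begin{proof}
For $x\in U_X$ and $u=\ad(x)E_l$, we have $\Delta(u)=u\otimes1+x_{(1)}t_lS(x_{(3)})\otimes\ad(x_{(2)})E_l$.
Conversely, let $u\ne0$ satisfy the condition.
Some $\partial_lu$ is nonzero, and it lies in $U_XU^0$.
Hence $l\notin X$ and $u\in U_X^+E_lU_X^+$.
Let $\mathrm{pr}:U^{\ge0}\to U_X^+U^0$ be the graded Hopf projection, and put $\Pi(y)=y_{(1)}S(\mathrm{pr}\,y_{(2)})$.
Then $\Pi(xE_lx')=\varepsilon(x')\ad(x)E_l$ for $x,x'\in U_X^+$, and the condition gives $\Pi(u)=u$.
Thus $u\in\fn_l$.

If $Z_\beta\in\fn_l$, $j\in X$ and $(\beta,\alpha_j)<0$, then $Z_\beta$ commutes with $F_j$.
By \eqref{eq:T-coproduct}, $T_j(Z_\beta)$ again satisfies the condition.
The last claim follows by induction from \eqref{eq:TZ}.
\end{proof}

\subsection{Modules and the reflection equation}

All modules are finite-dimensional and of type one, unless we say otherwise.
From now on, $V$ and $W$ are nontrivial simple $U$-modules.
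Their weights span $\Lambda$, so each $E_i$ and each $F_i$ acts nontrivially on them.
For an automorphism $\varphi$ of $U$, let $W^\varphi$ be the module with action $\pi_W\circ\varphi$.
The following lemma is essentially known \cite{Bow07,HJ12}.

\begin{lemma}\label{lem:schur}
For simple modules $V$ and $V'$, we have $\Hom_{U^-}(V,V')=\Hom_U(V,V')$.
\end{lemma}

\begin{proof}
We first show that a $U^{\le0}$-submodule $N$ of any module is a $U$-submodule.
Let $\nu$ be the sum of the weights of $N$, and let $N_n$ be the $q_i^n$-eigenspace of $t_i$.
The maps $F_i^n:N_n\to N_{-n}$ are injective for $n\geq 0$, so $(\nu,\alpha_i)\le0$.
Since $(\nu,\delta)=0$, equality holds for all $i$, and all these maps are bijective.
Then $N$ is spanned by the $F_i$-strings through the vectors $v\in N_n$ with $F_i^{n+1}v=0$.
Such vectors are killed by $E_i$, so $N$ is $E_i$-stable.

The space $\Hom_{U^-}(V,V')$ is spanned by maps which shift all weights by a fixed amount.
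By the above, such a map is zero or bijective.
If it is bijective, the shift is zero, because the weights of each module sum to zero.
Its graph is then a $U^{\le0}$-submodule, and hence a $U$-submodule.
\end{proof}

Let $\FF=\bigcup_n\bfk((z^{1/n}))$ be the field of Puiseux series.
The module $V_z$ is $V\otimes\FF$ with $\pi_{V,z}(u)=z^{\hgt\beta}\pi_V(u)$ for $u$ of degree $\beta$.
We define $W_{1/z}$, and $V_a$ for $a\in\bfk^\times$, in the same way.
The universal $R$-matrix has the form
\begin{equation}\label{eq:R}
R=\kappa\Big(1+\sum_i(q_i-q_i^{-1})F_i\otimes E_i+\cdots\Big).
\end{equation}
Here $\kappa$ acts by $q^{(\mu,\nu)}$ on a product of vectors of weights $\mu$ and $\nu$, and the omitted terms lie in $U^-_{-\beta}\otimes U^+_\beta$ with $\hgt\beta\ge2$.
It satisfies $R\Delta=\Delta^{\op}R$, $(\Delta\otimes\id)R=R_{13}R_{23}$ and $(\id\otimes\Delta)R=R_{13}R_{12}$.
We also have $(\omega\tau\otimes\omega\tau)R=R_{21}$ for every diagram automorphism $\tau$.
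On $M_z\otimes N_w$ it acts by a power series $R_{MN}(w/z)$.

\begin{definition}
A \emph{solution} is an invertible element $K\in\Hom(V,W)\otimes\FF$ which satisfies \eqref{eq:RE} as an identity of Puiseux series in $w$ over $\FF$.
We say that $K\in\Hom(V,W)\otimes\FF$ \emph{intertwines} $u\in U$ if $K\pi_{V,z}(u)=\pi_{W,1/z}(u)K$.
The algebra of all such $u$ is denoted by $\cI(K)$.
\end{definition}

\begin{remark}
If $W$ is $V$ or a dual of $V$, then the scalar factors relating our $R$-matrices to the usual rational ones cancel from \eqref{eq:RE}.
The choice of the principal grading is also harmless.
For a grading in which $E_i$ has degree $m_i\geq0$, not all zero, write $m_i=r+(\xi,\alpha_i)$ with $r\in\mathbb Q_{>0}$ and $\xi\in\Lambda$.
Let $z^\xi$ act by $z^{(\xi,\nu)}$ in weight $\nu$.
The solutions for that grading are then the operators $z^{-\xi}K(z^r)z^{-\xi}$.
\end{remark}

\section{Generalized Satake diagrams and the classification}
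\label{sec:statement}

\subsection{Quantum symmetric pair subalgebras}

Let $X\subsetneq I$, and let $\tau$ be a diagram automorphism with $\tau^2=\id$ and $\alpha_{\tau j}=-w_X\alpha_j$ for all $j\in X$.
The involution $\theta=-w_X\tau$ acts on $Q$ and $\Lambda$.
It negates $\delta$ and fixes $Q_X$.
It also fixes $\alpha_i-\alpha_{\tau i}$, since $(1-\theta)(\alpha_i-\alpha_{\tau i})\in Q_X$.
Put $U^0_\theta=U^0_{\Lambda^\theta}$ and
\[
\Ins=\{i\notin X\mid \tau i=i\text{ and }a_{ij}=0\text{ for all }j\in X\}=\{i\in I\mid\bar\alpha_i\perp\Lambda^\theta\}.
\]
We say that $(X,\tau)$ has \emph{restricted rank one} if $I\setminus X$ is a single $\tau$-orbit.
The $(-1)$-eigenspace of $\theta$ on $\mathbb Q\otimes Q$ contains $\delta$, and it has a basis of vectors $\alpha_l+w_X\alpha_{\tau l}$, one for each $\tau$-orbit in $I\setminus X$.
Hence, for any $l\notin X$,
\begin{equation}\label{eq:rank-one}
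\bar\alpha_l\in\Lambda^\theta\iff (X,\tau)\text{ has restricted rank one}\iff\Lambda^\theta=\Lambda .
\end{equation}

\begin{definition}\label{def:datum}
A \emph{datum} $(X,\tau,\mathbf c,\mathbf s)$ consists of $(X,\tau)$ as above and scalars $c_i\in\bfk^\times$, $s_i\in\bfk$ ($i\notin X$), with $s_i=0$ for $i\notin\Ins$.
Put $B_j=F_j$ for $j\in X$, and
\[
B_i=F_i+c_iT_{w_X}(E_{\tau i})t_i^{-1}+s_it_i^{-1}\qquad(i\notin X).
\]
Let $\Bcs$ be the algebra generated by $U_X$, $U^0_\theta$ and the $B_i$.
The datum is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] There are no $i\notin X$ and $j\in X$ with $\tau i=i$, $w_X\alpha_i=\alpha_i+\alpha_j$ and $a_{ij}=-1$.
\item[(A2)] If $i\notin X$, $a_{i,\tau i}=0$ and $w_X\alpha_i=\alpha_i$, then $c_i=c_{\tau i}$.
\item[(A3)] If $i,j\in\Ins$, $a_{ij}$ is odd and $s_j\ne0$, then
\begin{equation}\label{eq:exceptional}
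(q_i-q_i^{-1})^2s_i^2=-q_ic_i\,(q_i^m+2+q_i^{-m})
\end{equation}
for some odd $m$ with $1\le m\le-a_{ij}$.
\end{enumerate}
\end{definition}

Condition (A1) says that $(X,\tau)$ is a generalized Satake diagram \cite{RV20}, and (A2) is the usual condition of \cite{Let02,Kol14}.
The values \eqref{eq:exceptional} appear in \cite{BB10} and in a conjecture of \cite{RV20} on the equation without spectral parameter.
They come from characters of $B_{\mathbf c,\mathbf 0}$, which are studied in \cite{Sch26}.

For every datum, \cref{lem:primitive} and its proof give
\begin{equation}\label{eq:B-coproduct}
\Delta(B_i)\in B_i\otimes t_i^{-1}+1\otimes F_i+\sum_{\gamma>0}U_X^+U_\theta^0\otimes U^+_\gamma t_i^{-1}.
\end{equation}
Thus $\Bcs$ is a right coideal subalgebra.

We also need the automorphism $\phi$ of $U$ satisfying
\[
\phi|_{U_X}=\id,\qquad\phi(t_\mu)=t_{\theta\mu},\qquad\phi(F_i)=c_iT_{w_X}(E_{\tau i})t_i^{-1}\quad(i\notin X).
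\]
It is given by $\phi=\eta T_{w_X}\omega\tau$, where $\eta(u)=\chi(\beta)q^{(\theta\beta,\beta)/2}u\,t_{\theta\beta}$ in degree $\beta$, for a suitable character $\chi$ of $Q$.
Here we use $T_{w_X}(E_{\tau j})=-F_jt_j$ for $j\in X$.
On a module, $T_{w_X}$ is inner, and $\eta$ is implemented by a diagonal operator up to a shift $W\mapsto W_a$.
Therefore
\begin{equation}\label{eq:phi-shift}
W^\phi\cong(W^{\omega\tau})_a\qquad\text{for some }a\in\bfk^\times .
\end{equation}

The next result is the intertwining property of the standard universal $K$-matrix.
It is proved for the Kac--Moody quantum group and passes to $U$.

\begin{theorem}[{\cite[Sections 7 and 8]{AV22}}]\label{thm:AV}
If $(X,\tau,\mathbf c,\mathbf 0)$ is admissible, there is a formal sum $\Upsilon=\sum_{\theta\beta=-\beta}\Upsilon_\beta$ with $\Upsilon_\beta\in U^+_\beta$ and $\Upsilon_0=1$ such that $\Upsilon b=\phi^{-1}(b)\Upsilon$ for all $b\in B_{\mathbf c,\mathbf 0}$.
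\end{theorem}

\subsection{Chains of orthogonal roots and the main theorem}

\begin{definition}\label{def:chain}
An \emph{$X$-chain} is a sequence of roots obtained from the empty sequence by repeating the following operations.
\begin{enumerate}
\item[(C1)] Replace $(\beta_1,\dots,\beta_n)$ by $(\alpha_l,\beta_1,\dots,\beta_n)$, where $l\notin X$ and $(\beta_k,\alpha_l)=0$ for all $k$.
\item[(C2)] Replace $(\beta_1,\dots,\beta_n)$ by $(r_j\beta_1,\dots,r_j\beta_n)$, where $j\in X$ and $(\beta_k,\alpha_j)\le0$ for all $k$.
\end{enumerate}
\end{definition}

The members of an $X$-chain are mutually orthogonal and lie in the finite set $\bigcup_{l\notin X}\cW_X\alpha_l$.
So there are only finitely many $X$-chains.
For such a root $\beta$ and $a\in\bfk$, put
\[
\ex_\beta(a)=\sum_{n\ge0}a^nZ_\beta^n\prod_{m=1}^n\frac{q^{(\beta,\beta)}-1}{q^{m(\beta,\beta)}-1}.
\]
For any $l\in I$, let $\ex_l(a)$ be the same series with $E_l$ and $\alpha_l$ in place of $Z_\beta$ and $\beta$.
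These series act on modules as unipotent operators.
If $g$ is a product of such series, of operators $T_j$, and of their inverses, we write
\[
g\cdot K=\pi_{W,1/z}(g)\,K\,\pi_{V,z}(g)^{-1}.
\]

\begin{theorem}\label{thm:main}
Let $V$ and $W$ be nontrivial simple $U$-modules.
A nonzero element $K\in\Hom(V,W)\otimes\FF$ is a solution if and only if it is of one of the following types.
\begin{enumerate}
\item[\rm(I)] $K$ intertwines $\Bcs$ for an admissible datum $(X,\tau,\mathbf c,\mathbf s)$.
\item[\rm(II)] $K=\ex_{\beta_1}(a_1)\cdots\ex_{\beta_n}(a_n)\cdot K_0$, where $K_0$ is of type \textup{(I)} for a datum of restricted rank one, $(\beta_1,\dots,\beta_n)$ is a nonempty $X$-chain, and $a_1,\dots,a_n\in\bfk^\times$.
\end{enumerate}
A solution of type \textup{(I)} determines its datum.
For a given admissible datum, such a solution exists if and only if $W^\phi\cong V$, and it is then unique up to a factor in $\FF^\times$.
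\end{theorem}

\section{The coideal subalgebra of a solution}
\label{sec:coideal}

In this section, $K$ is a fixed solution.

\subsection{Definition and generators}

Let $B=B(K)$ be the largest right coideal contained in $\cI(K)$.
It is a subalgebra.
Put
\[
D=D(K)=B\cap U^{\ge0},\qquad L=L(K)=\{\mu\in\Lambda\mid t_\mu\in\cI(K)\}.
\]
The set $L$ is the orthogonal complement of the weights occurring in $K\in\Hom(V,W)\otimes\FF$.
It is thus a subspace, and $D$ is saturated.

Let the second legs of $R$ and $R_{21}$ act on $V_w$ and $W_{1/w}$, respectively, and put
\[
\KK=R_{21}\,K(w)_2\,R .
\]
This is a Puiseux series in $w$ over $U\otimes\Hom(V,W)$.
Let $C\subseteq U$ be the span of its coefficients.
We have $(\Delta\otimes\id)\KK=R_{32}\KK_{13}R_{23}$, so $C$ is a nonzero right coideal.
In particular, $C$ contains some $t_\mu$.
These observations apply to any invertible $K$, and \eqref{eq:RE} says precisely that $C\subseteq\cI(K)$.
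For a solution we therefore have $C\subseteq B$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[\rm(i)] We have $F_i\in U^{\ge0}B$ and $E_i\in BU^{\le0}$ for all $i\in I$.
\item[\rm(ii)] The heights of the positive roots $\sigma\alpha_i$ with $T_\sigma(E_i')\in B$ are bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $R=K(w)_2^{-1}R_{21}^{-1}\KK$, all coefficients of $R$ lie in $U^{\ge0}B$.
By \eqref{eq:R}, one of them is a nonzero multiple of some $t_\nu F_i$, because $E_i$ acts nontrivially on $V$ and the $\bar\alpha_j$ are distinct.
The claim for $E_i$ follows in the same way from $R_{21}=\KK R^{-1}K(w)_2^{-1}$.

If $u=T_\sigma(E_i')\in B$ has height $n$, then $z^{2n}K\pi_V(u)K^{-1}=\pi_W(u)\ne0$.
So $2n$ is at most the sum of the pole orders of $K$ and $K^{-1}$ at $z=0$.
\end{proof}

For a word $J=(j_1,\dots,j_n)$, write $F_J=F_{j_1}\cdots F_{j_n}$ and $|J|=\sum_k\alpha_{j_k}$.
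Fix a set $\mathcal J$ of words such that $(F_J)_{J\in\mathcal J}$ is a basis of $U^-$.

\begin{proposition}\label{prop:generators}
For each $i\in I$, the algebra $B$ contains an element $b_i\in F_i+U^{\ge0}$.
For any such choice, $(b_J)_{J\in\mathcal J}$ is a basis of $B$ as a left $D$-module and of $U$ as a left $U^{\ge0}$-module.
\end{proposition}

\begin{proof}
Let $U^-_n$ be the span of the words of length $n$ in the $F_i$.
Filter $U$ by the right coideals $\sum_{m\le n}U^{\ge0}U^-_m$, and let $M_n\subseteq U^{\ge0}U_n^-$ be the space of leading terms of order $n$ of elements of $B$.

Let $b=\sum y_JF_J\in B$ have order $n$, and let $J$ have length $n$.
Applying the form $yF_{J'}\mapsto\varepsilon(y)\delta_{JJ'}$ to the second leg of $\Delta(b)$ gives $y_J$.
Hence $M_n\subseteq DU_n^-$.
The space $M_n$ is a left $D$-module and is stable under conjugation by $U^0_L$.
It is also a subcomodule for the induced coaction $yF_J\mapsto\Delta(y)(F_J\otimes t_{-|J|})$.

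The subcomodule $N_n=M_n\cap U_n^-$ is graded.
Choose a graded complement $N'_n$ in $U_n^-$.
Then $M_n=DN_n\oplus(M_n\cap DN_n')$.
Suppose that the second summand is nonzero.
As $U$ is pointed, it contains an element $m\neq0$ with coaction $m\otimes t_\mu$.
We then have $m=\sum_\beta t_{\mu+\bar\beta}\,n_\beta$, where $n_\beta\in N_n'$ has degree $-\beta$ and $\mu+\bar\beta\in L$.
Conjugation by $U_L^0$ separates these terms, so each $n_\beta$ lies in $M_n$.
This is a contradiction.
Thus $M_n=DN_n$.

Lift bases of the spaces $N_n$ to $B$.
The lifts generate $B$ over $D$, and their leading terms are linearly independent over $U^{\ge0}$.
The leading terms of order one of $U^{\ge0}B$ therefore form the space $U^{\ge0}N_1$.
By \cref{lem:basic}(i), we get $F_i\in N_1$.
This gives $b_i$.
The last claim holds because $b_J$ has leading term $F_J$ and $M_n\subseteq DU^-_n$.
\end{proof}

\subsection{The graded case}

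\begin{theorem}\label{thm:graded}
If $D(K)$ is graded, then there is a datum such that $B(K)=\Bcs$ and $D(K)=U_X^+U^0_\theta$.
\end{theorem}

\begin{proof}
Put $X=\{j\mid E_j'\in D\}$.
By \cref{lem:basic}(ii), $X\ne I$.

We first show that $U_X\subseteq B$.
For $j\in X$, the element $E_j'b_j-q_j^2b_jE_j'$ lies in $D$.
By \eqref{eq:Eprime}, its component of degree zero is a nonzero multiple of $1-t_j^{-2}$.
Hence $\bar\alpha_j\in L$, and $K$ intertwines $E_j$ and $t_j$.
A linear map between finite-dimensional $U_{\{j\}}$-modules which commutes with $E_j$ and $t_j$ also commutes with $F_j$.
Thus $U_X\subseteq B$.

We next show that $D=U_X^+U_L^0$.
Otherwise, choose $ut_\mu\in D\setminus U_X^+U_L^0$ with $u\in U^+_\gamma$ and $\hgt\gamma$ minimal.
The term $t_\gamma t_\mu\otimes ut_\mu$ of its coproduct shows that $\bar\gamma+\mu\in L$.
It follows that $\gamma\notin Q_X$.
By minimality and \cref{lem:primitive}, $u\in\fn_l$ for some $l\notin X$.
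Multiplying by an element of $U_L^0$, we may assume that $\mu\perp Q_X$.
Then $B$ contains $\ad(U_X)(ut_\mu)=\fn_lt_\mu$, and so it contains $E_lt_\mu$.
Since $\bar\alpha_l+\mu\in L$, we get $E_l'\in D$, a contradiction.

Let $\theta$ be the orthogonal involution of $\Lambda$ with fixed space $L$.
It commutes with $w_X$.
Let $i\notin X$.
Applying $P_{-\bar\alpha_i}$ and passing to a component, we may assume that $b_i=F_i+\sum_\gamma u_\gamma t_i^{-1}$ with $u_\gamma\in U_\gamma^+$, and that $b_i$ is an eigenvector for conjugation by $U_L^0$.
Thus $\bar\gamma+\bar\alpha_i\perp L$ whenever $u_\gamma\ne0$.
The element $\Delta(b_i)-b_i\otimes t_i^{-1}-1\otimes F_i$ lies in $D\otimes U$.
As $D$ is graded, we obtain
\[
(\Delta(u_\gamma)-u_\gamma\otimes1)(t_i^{-1}\otimes1)\in D\otimes U\qquad\text{for each }\gamma .
\]
Let $\gamma\ne0$ and $u_\gamma\ne0$.
Then $\bar\gamma-\bar\alpha_i\in L$, and consequently $\bar\gamma=-\theta\bar\alpha_i$.
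If $\gamma\in Q_X$, then $u_\gamma t_i^{-1}\in D$, and we remove this term from $b_i$.
Otherwise $u_\gamma\in\fn_l$ for some $l\notin X$, by \cref{lem:primitive}.
For $j\in X$, the commutator $[E_j,b_i]$ lies in $D$.
Its component of degree $\gamma+\alpha_j$ is $\ad(E_j)(u_\gamma)t_i^{-1}$, which must therefore vanish.
So $u_\gamma$ is a multiple of $T_{w_X}(E_l)$, and $\bar\alpha_l=-w_X\theta\bar\alpha_i$.
This determines $l$.
We have shown that
\[
b_i=F_i+c_iT_{w_X}(E_{l})t_i^{-1}+s_it_i^{-1},
\]
where $\bar\alpha_l=-w_X\theta\bar\alpha_i$ if $c_i\ne0$, and $\bar\alpha_i\perp L$ if $s_i\ne0$.
Write $l=\tau i$ when $c_i\ne0$.

By \cref{prop:generators}, $B$ lies in the algebra generated by $U^{\le0}$, $U_X$ and the $E_{\tau i}$ with $c_i\ne0$.
By \cref{lem:basic}(i), this algebra contains every $E_l$.
Hence all $c_i$ are nonzero and $\tau$ permutes $I\setminus X$.
The orthogonal involution $-w_X\theta$ thus permutes all the $\bar\alpha_i$, so it extends $\tau$ to an involutive diagram automorphism.
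We have obtained a datum with $L=\Lambda^\theta$, and $B=\Bcs$ by \cref{prop:generators}.
\end{proof}

\section{Intertwiners of quantum symmetric pair subalgebras}
\label{sec:intertwiners}

In this section, $(X,\tau,\mathbf c,\mathbf s)$ is a datum, not assumed to be admissible.

\subsection{Intertwiners are solutions}

For the usual parameters and untwisted types, the uniqueness of intertwiners and the reflection equation for them are results of \cite{AV25}.
We need the following more precise statement.

\begin{proposition}\label{prop:intertwiner}
Suppose that $K\ne0$ intertwines $\Bcs$.
\begin{enumerate}
\item[\rm(i)] We have $W^\phi\cong V$. The operator $K$ is invertible and unique up to a factor in $\FF^\times$.
\item[\rm(ii)] The operator $K$ is a solution.
\item[\rm(iii)] We have $B(K)=\Bcs$ and $D(K)=U_X^+U_\theta^0$, and $K$ determines the datum.
\end{enumerate}
\end{proposition}

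\begin{proof}
(i) Choose $\xi\in\Lambda$ with $(\xi,\beta)=\hgt(\beta+\theta\beta)$ for all $\beta\in Q$.
This is possible because $\theta\delta=-\delta$.
Put $V'=W^\phi$ and $\tilde K=z^\xi K$.
Then $K$ intertwines $u$ if and only if
\begin{equation}\label{eq:Ktilde}
\tilde K\,\pi_{V,z}(u)=\pi_{V',z}(\phi^{-1}u)\,\tilde K .
\end{equation}
Both $B_i$ and $\phi^{-1}(B_i)$ lie in $F_i+U^{\ge0}$, so both act as $z^{-1}F_i+O(1)$.
The lowest coefficient of $\tilde K$ is therefore a nonzero $U^-$-linear map $V\to V'$.
By \cref{lem:schur}, it is an isomorphism of $U$-modules.
In particular, $K$ is invertible.
A linear form which is nonzero on the line $\Hom_U(V,V')$ is then injective on the $\FF$-space of all such $\tilde K$.
This proves uniqueness.
The same argument shows that an operator on $V_z$ commuting with all $B_i$ is a scalar.

(ii) Both sides of \eqref{eq:RE} are invertible $\Bcs$-linear maps $V_z\otimes V_w\to W_{1/z}\otimes W_{1/w}$, because $\Bcs$ is a right coideal.
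We claim that an endomorphism $A$ of the $\Bcs$-module $V_z\otimes V_w$ is a scalar.
If not, we may assume that $A=\sum_{r\ge0}A_rw^r$ is traceless and $A_0\ne0$.
By \eqref{eq:B-coproduct}, $B_i$ acts as $w^{-1}(1\otimes F_i)+B_i\otimes t_i^{-1}+O(w)$.
By \cref{lem:schur}, $A_0=A'\otimes1$, and the next order gives
\[
[A',B_i]\otimes t_i^{-1}=[1\otimes F_i,A_1].
\]
Take the trace over the second factor.
The trace of $t_i^{-1}$ is nonzero, so $A'$ commutes with all $B_i$.
Thus $A_0$ is a traceless scalar, which is a contradiction.

The left side of \eqref{eq:RE} is therefore $\zeta$ times the right side, for some scalar $\zeta$.
By (i) and \eqref{eq:phi-shift}, $R_{WW}(w/z)_{21}$ is conjugate to $R_{VV}(w/z)$.
Comparing determinants shows that $\zeta$ is a root of unity.
The coefficient space $C$ of $\KK$ contains some $t_\mu$, so $t_\mu K=\zeta Kt_\mu$.
All eigenvalues of $t_\mu$ are powers of $q$, and hence $\zeta=1$.

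(iii) We have $\Bcs\subseteq B(K)$.
Starting with $D(K)$, apply \cref{lem:reflection}(ii) successively along a reduced word for $w_X$, and call the result $D'$.
Suppose that $D'\not\subseteq U^0$.
Then $D(K)$ contains an element $u=T_{w_X}(E_l'+\epsilon t_l^{-1})$, and $l\notin X$ because $u\in U^{\ge0}$.
We have $\phi^{-1}(u)\in\bfk^\times F_{\tau l}t_\mu+U^0$ for some $\mu$.
So $\pi_{V',z}(\phi^{-1}u)$ has a pole at $z=0$, while $\pi_{V,z}(u)$ does not.
This contradicts \eqref{eq:Ktilde}, since the lowest coefficient of $\tilde K$ is invertible.

Thus $D'\subseteq U^0$ and $D(K)=U_X^+U^0_{L(K)}$.
By \cref{thm:graded}, $B(K)$ is attached to a datum with the same $X$.
Two elements of $B(K)\cap(F_i+U^{\ge0})$ differ by an element of $D(K)$.
This determines $\tau i$, $c_i$ and $s_i$, so the two data agree.
\end{proof}

\subsection{Admissibility and existence}

\begin{theorem}\label{thm:existence}
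A nonzero intertwiner of $\Bcs$ exists if and only if the datum is admissible and $W^\phi\cong V$.
\end{theorem}

We prepare for the proof as follows.
Suppose that a nonzero intertwiner exists.
Put $D=U_X^+U_\theta^0$ and $\lambda_{ij}=(1-a_{ij})\alpha_i+\alpha_j$.
By \cref{prop:generators,prop:intertwiner} and $p_{ij}(F_i,F_j)=0$, there are unique relations
\begin{equation}\label{eq:Serre}
p_{ij}(B_i,B_j)=\sum_{J\in\mathcal J,\ |J|<\lambda_{ij}}y_JB_J,\qquad y_J\in D .
\end{equation}

\begin{lemma}\label{lem:split}
For distinct $i,j\in\Ins$, the relation \eqref{eq:Serre} has the form
\begin{equation}\label{eq:split}
\sum_{m,n}g_{mn}B_i^mB_jB_i^n=f(B_i)
\end{equation}
with $g_{mn}\in\bfk$ and a polynomial $f$.
The polynomial $g(x,y)=\sum g_{mn}x^my^n$ does not depend on $\mathbf s$.
For $y\in\bfk$, we have $g(y,y)=0$ if and only if $a_{ij}$ is even or $y$ is one of the values of $s_i$ allowed by \eqref{eq:exceptional}.
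\end{lemma}

\begin{proof}
The coefficients $y_J$ lie in the algebra generated by $E_l,F_l,t_l^{\pm1}$ ($l=i,j$).
This algebra meets $D$ in $\bfk$, which gives \eqref{eq:split}.
Put $N=-a_{ij}$.
The polynomial $g$ is monic of degree $N+1$ in $x$.

Put $B_i(y)=F_i+c_iE_it_i^{-1}+yt_i^{-1}$, so that
\begin{equation}\label{eq:By}
\Delta(B_i(y))=B_i(y)\otimes t_i^{-1}+1\otimes B_i(0).
\end{equation}
Apply $\Delta$ to \eqref{eq:split}, and keep the terms in which the degree of the second leg has $\alpha_j$-coefficient $-1$.
Their first legs lie in the polynomial ring $\bfk[B_i]$.
Specializing $B_i$ to $y$ gives $\sum g_{mn}B_i(y)^mF_jB_i(y)^n=0$.
Apply this to the generator $v$ of the parabolic Verma module $U^-/U^-F_i$ of highest weight zero.
We get $g(B_i(y),y)F_jv=0$.
The vector $F_jv$ is a highest weight vector of a simple $U_{\{i\}}$-module $L_N$ of dimension $N+1$, and it is cyclic for $B_i(y)$.
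Hence $g(x,y)$ is the characteristic polynomial of $B_i(y)$ on $L_N$.

Write $y=\rho(u+u^{-1})$, where $\rho^2=-q_ic_i/(q_i-q_i^{-1})^2$.
The eigenvalues of $B_i(y)$ on $L_N$ are $\rho(q_i^mu+q_i^{-m}u^{-1})$ for $m=N,N-2,\dots,-N$.
For $N=1$ this follows from the characteristic polynomial $x^2-(q_i+q_i^{-1})xy+y^2-q_ic_i$.
In general it follows by induction from \eqref{eq:By} and $L_N\otimes L_1\cong L_{N+1}\oplus L_{N-1}$.
Such an eigenvalue equals $y$ exactly when $m=0$ or $u^2=q_i^{-m}$.
This proves the last claim.
\end{proof}

\begin{proof}[Proof of \cref{thm:existence}]
Suppose that a nonzero intertwiner exists.
We know that $W^\phi\cong V$, and we check the three conditions.

Assume that $i,j$ violate (A1).
Then $a_{ji}=-1$, $q_j=q_i$, and $B_i=F_i+c_iZt_i^{-1}$ with $Z=E_jE_i-q_i^{-1}E_iE_j$.
The element $p=p_{ij}(B_i,F_j)$ has order at most one in $F_i$, and it is invariant under $(E_i,F_i)\mapsto(-E_i,-F_i)$.
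So no word in \eqref{eq:Serre} contains $i$, and $p\in U_XU_\theta^0$.
On the other hand, modulo $\sum_lE_lU+\sum_lUF_l$ we have $F_iF_jZ\equiv-H_it_j^{-1}$ and $F_jF_iZ\equiv q_i^{-1}H_jt_i$.
Hence
\[
p\equiv c_i(q_i+q_i^{-1})H_it_i^{-1}t_j^{-1}+c_iq_i^{-1}H_j .
\]
Here $t_i^{-2}t_j^{-1}$ has a nonzero coefficient.
But $2\bar\alpha_i+\bar\alpha_j$ is nonzero and is negated by $\theta$.
This contradiction proves (A1).

In the situation of (A2), put $j=\tau i$.
Then $[B_i,B_j]=c_iH_jt_i^{-1}-c_jH_it_j^{-1}$ lies in $U_\theta^0$.
The coefficient of $t_i^{-1}t_j^{-1}$ must vanish, so $c_i=c_j$.

In the situation of (A3), the terms of \eqref{eq:split} whose degree does not involve $\alpha_j$ give $s_j\sum g_{mn}B_i^mt_j^{-1}B_i^n=f(B_i)$.
The two sides lie in $U_{\{i\}}t_j^{-1}$ and $U_{\{i\}}$, respectively.
Since $a_{ij}$ is odd, $\bar\alpha_j\notin\mathbb Z\bar\alpha_i$, so both sides vanish.
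The counit gives $s_jg(s_i,s_i)=0$, and (A3) follows from \cref{lem:split}.

Conversely, suppose that the datum is admissible and $W^\phi\cong V$.
By \cref{thm:AV} and \eqref{eq:Ktilde}, the power series $\pi_{V,z}(\Upsilon)$ yields a nonzero intertwiner $K$ of $B:=B_{\mathbf c,\mathbf 0}$.
For the rest of the proof, $B_i$ denotes the generator of this algebra.
Over $D$, the algebra $B$ is presented by \eqref{eq:Serre} and
\[
t_\mu B_i=q^{-(\mu,\alpha_i)}B_it_\mu\quad(\mu\in\Lambda^\theta),\qquad [E_j,B_i]=\delta_{ij}H_j\quad(j\in X).
\]
Indeed, these relations reduce every product to the basis of \cref{prop:generators}.

We claim that $B$ has a character $\chi$ with $\chi|_D=\varepsilon$ and $\chi(B_i)=s_i$, where $s_i=0$ for $i\in X$.
The last two families of relations are clearly respected.
Consider \eqref{eq:Serre}.
If $i,j\notin\Ins$, then $\chi$ agrees with the counit on all its terms.
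If exactly one of $i,j$ lies in $\Ins$, then $U_\theta^0$ acts on each term by a nontrivial character, so $\chi$ kills each term.
If $i,j\in\Ins$, then $f=0$ in \eqref{eq:split} by parity in $\alpha_j$, and the required equality $s_jg(s_i,s_i)=0$ follows from (A3).
This proves the claim.

By \cref{prop:intertwiner}, the coefficients of $\KK$ lie in $B$, and $\KK\Delta(b)=\Delta(b)\KK$ for $b\in B$.
Hence $(\chi\otimes\id)\KK$ intertwines $(\chi\otimes\id)\Delta(B)=\Bcs$.
It is nonzero because $C$ contains some $t_\mu$.
\end{proof}

\section{Gauge transformations and triangular solutions}
\label{sec:gauge}

\subsection{Reduction to the graded case}

\begin{lemma}\label{lem:gauge}
Let $K$ be invertible.
Suppose either that $g=\ex_j(a)$ and $K$ intertwines $t_j$, or that $g=T_j$ and $K$ intertwines $F_j$.
Then $g\cdot K$ is a solution if and only if $K$ is.
\end{lemma}

\begin{proof}
Write the action of $g$ on a tensor product as $G=g_1Y$.
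In the first case, the $q$-binomial theorem shows that $Y$ is a power series in $t_j\otimes E_j$.
In the second case, $Y=(1\otimes T_j)\Theta_j$ by \eqref{eq:T-coproduct}.
In both cases, $K$ intertwines the first leg of $Y$.
The identity $RG=G_{21}R$ gives $g_2^{-1}Rg_1=Y_{21}RY^{-1}$.
For $K'=g\cdot K$, we obtain
\[
K_2'RK_1'=g_2K_2Y_{21}RY^{-1}K_1g_1^{-1}=G_{21}\,K_2RK_1\,G^{-1}.
\]
Similarly, $K_1'R_{21}K_2'=G\,K_1R_{21}K_2\,G_{21}^{-1}$.
Thus replacing $K$ by $K'$ multiplies both sides of \eqref{eq:RE} by $G$ on the left and by $G^{-1}$ on the right.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $K$ be a solution such that $D(K)$ is not graded.
Then there are solutions $K=K^{(0)},\dots,K^{(m)}$ and $K'$, nodes $j_1,\dots,j_m,l$, and $a\in\bfk^\times$ with the following properties.
\begin{enumerate}
\item[\rm(i)] For $1\le k\le m$, $K^{(k)}$ intertwines $F_{j_k}$ and $K^{(k-1)}=T_{j_k}\cdot K^{(k)}$.
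\item[\rm(ii)] $K'$ intertwines $t_l$ and $K^{(m)}=\ex_l(a)\cdot K'$.
\item[\rm(iii)] $\dim L(K')>\dim L(K^{(m)})=\dim L(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $D_0=D(K)$.
As long as $D_{k-1}$ contains some $E'_{j_k}$, put
\[
D_k=D_{k-1}^{[j_k]},\qquad K^{(k)}=T_{j_k}^{-1}\cdot K^{(k-1)}.
\]
Then $\cI(K^{(k)})=T_{j_k}^{-1}\cI(K^{(k-1)})$ contains $D_k$ and $F_{j_k}$.
By \cref{lem:gauge}, $K^{(k)}$ is a solution.
We also have $L(K^{(k)})=r_{j_k}L(K^{(k-1)})$ and $D_k\cap U^0=U^0_{L(K^{(k)})}$.

The elements $T_{j_1}\cdots T_{j_{k-1}}(E'_{j_k})$ lie in $D(K)$.
Their degrees are thus positive roots, so the word $j_1j_2\cdots$ is reduced and these roots are distinct.
By \cref{lem:basic}(ii), the process stops at some $D_m$ which contains no $E_j'$.

If $D_m\subseteq U^0$, then $D(K)$ is graded by \cref{lem:reflection}(ii).
Hence $D_m$ contains an element $E_l'+\epsilon t_l^{-1}$ with $\epsilon\ne0$.
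We have $\bar\alpha_l\perp L(K^{(m)})$, since otherwise conjugation would separate the two summands.
The definition of $\ex_l$ gives $\ex_l(q_l^2a)=(1+(q_l^2-1)aE_l)\ex_l(a)$, and so
\begin{equation}\label{eq:shift}
\ex_l(a)\,t_l^{-1}\,\ex_l(a)^{-1}=t_l^{-1}+(q_l^2-1)aE_l' .
\end{equation}
Choose $a$ with $(q_l^2-1)a\epsilon=1$, and put $K'=\ex_l(a)^{-1}\cdot K^{(m)}$.
Then $K'$ intertwines $t_l$ and all $t_\mu$ with $\mu\in L(K^{(m)})$.
It is a solution by \cref{lem:gauge}.
\end{proof}

\subsection{Proof of the classification}

Let $K_0$ be of type (I) with datum $(X,\tau,\mathbf c,\mathbf s)$.
Let $(\beta_1,\dots,\beta_n)$ be an $X$-chain, assumed to be empty unless the datum has restricted rank one.
For $a_1,\dots,a_n\in\bfk^\times$, consider
\begin{equation}\label{eq:normal-form}
K=x\cdot K_0,\qquad x=\ex_{\beta_1}(a_1)\cdots\ex_{\beta_n}(a_n).
\end{equation}
These are exactly the operators of type (I) or (II).
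For $l\notin X$, we have
\begin{equation}\label{eq:no-n}
\cI(K_0)\cap\fn_l=0\qquad\text{if the datum has restricted rank one}.
\end{equation}
Otherwise this $U_X$-submodule would contain $E_l$, and then $E_l'\in D(K_0)$, contrary to \cref{prop:intertwiner}(iii).

\begin{lemma}\label{lem:moves}
Let $K$ be as in \eqref{eq:normal-form}, and let $j\in I$.
\begin{enumerate}
\item[\rm(i)] $K$ intertwines $t_j$ if and only if $\bar\alpha_j\in\Lambda^\theta$ and $(\beta_k,\alpha_j)=0$ for all $k$.
If in addition $j\in X$, then $\ex_j(a)\cdot K=K$.
\item[\rm(ii)] $K$ intertwines $F_j$ if and only if $j\in X$ and $(\beta_k,\alpha_j)\le0$ for all $k$.
In this case, $T_j\cdot K=\ex_{r_j\beta_1}(a_1)\cdots\ex_{r_j\beta_n}(a_n)\cdot K_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $n=0$.
If $K_0$ intertwines $F_j$, then $F_j\in B(K_0)$ and $B_j-F_j\in D(K_0)$, which forces $j\in X$.
The other claims follow from \cref{prop:intertwiner}(iii).

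Now let $n>0$, so that $K_0$ intertwines all of $U^0$.
Suppose that $K$ intertwines a homogeneous element $u$.
Then so does $t_\mu Kt_\mu^{-1}$, which is obtained from $K$ by replacing each $a_k$ with $q^{(\mu,\beta_k)}a_k$.
The $\bar\beta_k$ are linearly independent, so these parameters are Zariski dense in $\bfk^n$.
Hence $K_0$ intertwines $x^{-1}ux$ for all values of the $a_k$.
The constant and linear terms show that $K_0$ intertwines $u$ and every $[u,Z_{\beta_k}]$.
We have
\[
[t_j,Z_\beta]=(q^{(\beta,\alpha_j)}-1)Z_\beta t_j,\qquad [F_j,Z_\beta]=\ad(F_j)(Z_\beta)t_j^{-1}.
\]
By \cref{lem:primitive}, for $j\in X$ the vector $\ad(F_j)Z_\beta$ vanishes exactly when $(\beta,\alpha_j)\le0$.
Together with \eqref{eq:no-n} and the case $n=0$, this shows that the stated conditions are necessary.

They are sufficient because $t_j$, respectively $F_j$, then commutes with $x$.
If $j\in X$ is orthogonal to all $\beta_k$, then $E_j$ also commutes with $x$, so $\ex_j(a)\cdot K=K$.
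The last formula follows from \eqref{eq:TZ} and $T_j\cdot K_0=K_0$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
By \cref{prop:intertwiner,thm:existence}, the operators of type (I) are solutions, and the last two assertions of the theorem hold.
By \cref{lem:moves}, the operations (C1) and (C2) are instances of \cref{lem:gauge}.
So the operators of type (II) are solutions as well.

Conversely, let $K$ be a solution.
We show by induction on the codimension of $L(K)$ that $K$ has the form \eqref{eq:normal-form}.
If $D(K)$ is graded, then $K$ is of type (I) by \cref{thm:graded,thm:existence}.
Otherwise we apply \cref{prop:reduction}.
By induction, $K'$ has the form \eqref{eq:normal-form}.
It intertwines $t_l$, and $\ex_l(a)\cdot K'\ne K'$.
By \cref{lem:moves}(i), we have $l\notin X$ and $\bar\alpha_l\in\Lambda^\theta$, and $\alpha_l$ is orthogonal to the chain.
By \eqref{eq:rank-one}, the datum has restricted rank one.
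Thus $K^{(m)}$ has the form \eqref{eq:normal-form}, with the chain extended by (C1).
Applying \cref{lem:moves}(ii) $m$ times shows that $K$ has this form too.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:rational}
Every solution is a scalar multiple of a matrix of rational functions of $z$.
A solution exists if and only if $V\cong(W^{\omega\tau})_a$ for some $a\in\bfk^\times$ and some diagram automorphism $\tau$ with $\tau^2=\id$.
\end{corollary}

\begin{proof}
The intertwiners of $\Bcs$ are defined by linear equations over $\bfk(z)$ and form a space of dimension at most one.
The factors $\ex_\beta(a)$ act by Laurent polynomials.
This proves the first claim.
The condition in the second claim is necessary by \eqref{eq:phi-shift}.
For sufficiency, take $X=\emptyset$, $\mathbf s=\mathbf 0$ and all $c_i$ equal to $c$.
As $c$ varies, the shift in \eqref{eq:phi-shift} takes every value.
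\end{proof}

\begin{corollary}\label{cor:triangular}
Let $K$ be of type \textup{(II)}.
Then all weights of $K\in\Hom(V,W)\otimes\FF$ lie in the cone $\sum_k\mathbb Z_{\ge0}\bar\beta_k$, each $\bar\beta_k$ occurs, and the component of weight zero is $K_0$.
Moreover, $K$ is not of type \textup{(I)}.

In particular, if $W=V$ and a solution is diagonally conjugate to a symmetric matrix in a basis of weight vectors, then it is of type \textup{(I)}.
If $V$ and $W$ have different characters, then all solutions are of type \textup{(I)}.
\end{corollary}

\begin{proof}
The component of weight $\bar\beta_k$ is $a_k(Z_{\beta_k}K_0-K_0Z_{\beta_k})$, which is nonzero by \eqref{eq:no-n}.
The other claims on weights are clear.
They imply the last two sentences, because a symmetric matrix has a symmetric set of weights and $K_0$ is invertible.

Suppose that $K$ is also of type (I), for a subset $X'$.
Write $K=g\cdot K'$, where $g=\ex_j(a)$ or $g=T_j$ is the last operation in the construction of the chain.
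By \eqref{eq:shift} or by $T_j(F_j)=-E_j'$, the algebra $D(K)$ contains some $E_j'+\epsilon t_j^{-1}$.
Hence $j\in X'$ and $K'=K$.
Repeating this argument gives $K=K_0$, a contradiction.
\end{proof}

\begin{remark}
The classification also covers analytic solutions.
Let $\bfk=\mathbb C$ and $W=V$, normalize the $R$-matrix to be rational, and let $K$ be a generically invertible meromorphic solution on a connected open subset of $\mathbb C^\times$.
The Zariski closure $\Gamma$ of its graph in $\mathbb C^\times\times PGL(V)$ is irreducible, and \eqref{eq:RE} holds on $\Gamma\times\Gamma$.
Every $\FF$-point of the generic fibre of $\Gamma\to\mathbb C^\times$ is therefore a solution, and it is rational by \cref{cor:rational}.
Since $\FF$ is algebraically closed, this fibre is a single rational point.
Thus $K$ is a scalar multiple of a rational solution.
\end{remark}

\section{Examples}
\label{sec:examples}

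\subsection{The six-vertex model}

Take type $A_1^{(1)}$ with $I=\{0,1\}$ and $d_i=1$.
Let $V=W=\bfk^2$, where $E_1$ and $F_0$ act by the matrix unit $e_{12}$, and $F_1$ and $E_0$ act by $e_{21}$.
It is known \cite{dVGR94} that the solutions are proportional to
\[
K(z)=\begin{pmatrix}\xi z+\xi'z^{-1}&k(z^2-z^{-2})\\ k'(z^2-z^{-2})&\xi z^{-1}+\xi'z\end{pmatrix}.
\]
\Cref{thm:main} divides the invertible members of this family as follows.

The case $kk'\ne0$ corresponds to $X=\emptyset$ and $\tau=\id$, with
\[
k=qc_1k',\quad k'=qc_0k,\quad \xi=-(q-q^{-1})s_1k',\quad \xi'=-(q-q^{-1})s_0k .
\]
The diagonal solutions correspond to the three diagrams of restricted rank one.
These are $X=\emptyset$ with $\tau\ne\id$ when $\xi\xi'\ne0$, $X=\{1\}$ when $\xi=0$, and $X=\{0\}$ when $\xi'=0$.
Each of them has two nonempty chains, which give the upper and the lower triangular solutions.
For instance, if $K_0$ is diagonal, then
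\[
\ex_1(a)\cdot K_0=K_0-a\xi(z^2-z^{-2})e_{12}.
\]
For $X=\{1\}$ this operation is trivial, and the upper triangular solutions come from the chain $(\alpha_0+2\alpha_1)$ instead.

\subsection{Triangular solutions in arbitrary type}

Let $U$ be untwisted, let $X=I\setminus\{0\}$, and let $\tau$ be the opposition involution of $X$, extended by $\tau0=0$.
Every datum with this diagram is admissible and has restricted rank one.
So each nontrivial simple module $V$ has a solution $K_0$, with $W=V^{\phi^{-1}}$, which intertwines the finite type subalgebra $U_X$.

The orbit $\cW_X\alpha_0$ consists of the roots $\delta+\alpha$, where $\alpha$ is a long root of $X$.
Each of them is an $X$-chain of length one, by (C1) and (C2).
If $\alpha$ is orthogonal to the highest root, then $(\alpha_0,\delta+\alpha)$ is an $X$-chain of length two.
In type $E_8^{(1)}$, for example, the chains of length one give $240$ one-parameter families of triangular solutions $\ex_{\delta+\alpha}(a)\cdot K_0$ for every $V$.
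By \cref{cor:triangular}, none of these solutions is an intertwiner of a quantum symmetric pair subalgebra.

\end{document}
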